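\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\JJ}{\mathcal{J}}

\begin{document}

\title[Hard spheres with mean field interaction]{Hard spheres with mean field interaction: the Vlasov--Poisson--Boltzmann equation in the limit of vanishing noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ hard spheres of diameter $N^{-1/2}$ which also interact through a mean field force, possibly the repulsive Coulomb force. Their velocities are perturbed by a Brownian noise which may vanish like a power of $N$. We prove that the empirical measure converges at an algebraic rate to the solution of the Vlasov--Poisson--Boltzmann equation, on every time interval where this solution is smooth, and we identify the limit on sample path space. The proof combines a cavity argument with a transportation inequality.
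\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In a gas of charged particles each particle feels the weak force of all the others, and from time to time it hits one of them. Kinetic theory describes the first effect by a Vlasov term and the second by a Boltzmann collision operator. The purpose of this paper is to derive from a particle system the equation which contains both.

\medskip

Each effect has been much studied separately. For Lipschitz {\bf mean field} forces, Sznitman's coupling \cite{Szn} compares the particles with independent processes. F.~Bolley \cite{Bol} turned this coupling into deviation bounds for the empirical measure of the paths, and raised the question of less regular interactions. The Coulomb force was reached in the plane in \cite{BJS,DJ}, and in dimension three with a fixed noise in \cite{FW,JW}. Less singular forces are treated with a vanishing noise in \cite{NN}. The limit equations in these works have no collision operator.

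For {\bf collisions}, Lanford \cite{Lan} derived the Boltzmann equation for short times (see also \cite{GST}). Deng, Hani and Ma \cite{DHM} extended the derivation to the lifespan of the regular solution, and \cite{OAI} covers potentials of finite range. These theorems need no noise, but they allow no force between distant particles. Interactions of infinite range have been handled in a linear setting \cite{Ayi}, and models with random collision rules in \cite{Rez}.

\medskip

The two theories do not combine directly. Mean field methods rely on the stability of trajectories, whereas a collision turns an error on a position into an error $N^{1/2}$ times larger on a velocity. Collisional methods rely on the fact that particles which have not met have no influence on each other, and this fails in a mean field. To our knowledge no nonlinear Vlasov--Boltzmann equation has been derived from particles with mechanical collisions, even for a smooth force and a short time.

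We give such a derivation for hard spheres whose velocities are perturbed by a small Brownian noise. It covers the repulsive Coulomb force and the whole lifespan of the smooth solution. As in the work of Olla, Varadhan and Yau \cite{OVY} on the Euler equations, the noise may be taken so weak that it disappears from the limit. The next section contains the statements and an outline of the proofs.

\section{Statement of the results}

\subsection{Some notation and definitions}

Positions belong to the unit torus $\T$, on which $|x|$ is the distance to the origin, and $z=(x,v)$ is a point of $\T\times\R^3$. We write $W_1$ for the {\bf Wasserstein distance} of order one on this phase space. We write $W_{1,[0,T]}$ for the same distance on the space $\CC$ of continuous paths from $[0,T]$ to $\T$, with the uniform metric.

The {\bf relative entropy} is denoted by $H$. We shall use the following transportation inequality of Marton \cite{Mar} (see \cite[Chapter 8]{BLM}). If $\mu$ is a product probability measure and $\lambda\ll\mu$, there are random vectors $\xi$ and $\xi'$, with laws $\lambda$ and $\mu$, such that
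\begin{equation}\label{marton}
\ee\sum_i\Big(\pp[\xi_i\neq\xi_i'\,|\,\xi]^2+\pp[\xi_i\neq\xi_i'\,|\,\xi']^2\Big)\le 2H(\lambda|\mu).
\end{equation}
It is obtained by coupling the coordinates maximally one after the other, from the chain rule and the inequality $p(1-1/p)_+^2+(1-p)_+^2\le 2(p\log p-p+1)$.

\subsection{Interacting particle systems}

Let $\eps=N^{-1/2}$. We consider $N$ spheres of diameter $\eps$, with states $Z^i_t=(X^i_t,V^i_t)$. Between collisions they solve
\begin{equation}\label{eds}
dX^i_t=V^i_t\,dt,\qquad dV^i_t=F^i_t\,dt+\sqrt{2\nu}\,dB^i_t,\qquad F^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t),
\end{equation}
where the $B^i$ are independent Brownian motions and $K=-\nabla W$. When $X^j=X^i+\eps n$ with $|n|=1$, the velocities $v$ of $i$ and $v_*$ of $j$ become
\[
v'=v-u\,n,\qquad v_*'=v_*+u\,n,\qquad\text{where } u=(v-v_*)\cdot n .
\]
Initially the particles are independent with density $f_0$, conditioned not to overlap. The Appendix shows that this dynamics is well defined.

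The expected limit is the equation
\begin{equation}\label{edp}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=Q(f,f)+\bar\nu\,\Delta_vf,\qquad E_t=K*\!\int f_t\,dv,
\end{equation}
with $\bar\nu\in[0,1]$. The hard sphere operator is given by $\int\varphi\,Q(f_t,f_t)=\int f_t\,\JJ_t\varphi$, where
\[
\JJ_t\varphi(x,v)=\int_{\R^3\times S^2}u_+\,f_t(x,v_*)\,\big[\varphi(x,v')-\varphi(x,v)\big]\,dv_*\,dn .
\]
We make two assumptions.

\smallskip
\noindent{\bf (H1)} The potential $W$ is even, bounded below and of class $C^2$ away from the origin, with $|\nabla W(x)|\le C|x|^{-2}$ and $|D^2W(x)|\le C|x|^{-3}$.

\smallskip
\noindent{\bf (H2)} The probability densities $(f_t)_{0\le t\le T}$ solve \eqref{edp}. The function $f$ and its derivatives in $(t,x,v)$ up to order four are continuous and bounded by $Ce^{-|v|^2/C}$.

\smallskip
Assumption (H1) holds for all even $C^2$ potentials and for the repulsive Coulomb potential, $-\Delta W=\delta_0-1$. In the latter case, with $\bar\nu=0$, equation \eqref{edp} is the Vlasov--Poisson--Boltzmann system. Guo \cite{Guo} constructed global classical solutions of this system near a Maxwellian. For perturbations which are small in a Sobolev space of high enough order, they satisfy (H2) for every $T$.

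Let $\hat\mu^N_t=\frac1N\sum_i\delta_{Z^i_t}$. Our main result is

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}. There is a constant $C$, depending only on $T$, $W$ and $f$, such that
\[
\sup_{0\le t\le T}\ee\,W_1(\hat\mu^N_t,f_t)\le e^{C\sqrt{\log N}}\Big(N^{-1/25000}+|\nu-\bar\nu|\Big)
\]
for all $N\ge C$ and all $\nu\in[N^{-1/10000},1]$.
\end{theorem}

Taking $\nu=N^{-\delta}$ with $0<\delta\le10^{-4}$, we obtain the Vlasov--Poisson--Boltzmann system with no diffusion term. Taking $\nu=\bar\nu>0$, we obtain the same system in a heat bath.

\medskip

We now turn to the {\bf trajectories}. Consider the Markov process with initial law $f_0$ and generator
\[
\LL_t=v\cdot\nabla_x+E_t\cdot\nabla_v+\bar\nu\Delta_v+\JJ_t .
\]
Its jump rates are locally bounded. Since $\LL_t|v|^2\le C(1+|v|^2)$, it does not explode and has bounded second moments. Let $\mu_{[0,T]}$ be the law on $\CC$ of its position, and let $\hat\mu^N_{[0,T]}$ be the empirical measure of the paths $X^i$.

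\begin{theorem}\label{path}
Under the assumptions of Theorem \ref{main}, suppose that $|\nu-\bar\nu|\le N^{-\delta}$ for some $\delta>0$. Then $\ee\,W_{1,[0,T]}(\hat\mu^N_{[0,T]},\mu_{[0,T]})\to0$ as $N\to\infty$.
\end{theorem}

By exchangeability \cite{Szn}, this is equivalent to propagation of chaos on $\CC$.

Let us say what these results do not give. The noise is essential to our proof, and we have no result for $\nu=0$; when $W=0$, much more is known \cite{DHM}. The exponents are far from optimal. The bounds hold in expectation, and we do not obtain Gaussian tails as in \cite{Bol}. The lower bound on $W$ excludes gravitation.

\medskip

The proof is a Gronwall argument over short time steps. We follow a decreasing set of particles whose empirical measure lies below $f_t$ at a mesoscopic scale. The other particles are given up. They may cluster and recollide in any way, and we control only their total energy.

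The key point is that they cannot aim at the particles which remain. Until its first contact, a particle acts on the others only through the mean field, and over one step this action can be hidden in the noise by Girsanov's theorem. The particle is therefore hit about as often as an independent copy of itself would be. Thus particles are lost at a rate proportional to the number already lost. The collisions among the remaining particles are then computed by coupling them with independent ones through \eqref{marton}.

Several ingredients come from earlier work. Decoupling a few particles by a partial Girsanov transform was done in \cite{JTT} and more recently in \cite{CRT}. The separation of good and bad particles appears in \cite{FP}. The use of translation invariance for a colliding pair is borrowed from cluster expansions \cite{BGSS}.

\medskip

Here is the {\bf plan of the paper}. Section \ref{secind} studies one time step for independent particles. Section \ref{seccav} bounds the number of particles lost in a step, and Section \ref{seccou} couples the remaining ones with independent particles. Both theorems are proved in Section \ref{secfin}. The Appendix deals with the existence of the dynamics and with the initial law.

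\section{Preliminary results on independent particles}\label{secind}

\subsection{Scales and dominated families}

From now on $N$ is large and $C$ denotes constants depending only on $T$, $W$ and $f$. A quantity is \emph{negligible} if it is $O(N^{-p})$ for every $p$, and negligible terms are omitted from inequalities. Adding a constant to $W$, we assume that $W\ge0$.

The time step is $h=T/\lceil TN^{1/100}\rceil$, so that $\nu\ge h^{0.01}$ and $\eps\le Ch^{50}$. We set
\begin{gather*}
h_1=h^{1.015},\qquad h_2=h^{1.005},\qquad u_0=h^{0.005},\qquad \eta=h^{0.004},\\
R=h^{0.6},\qquad \Lambda=h^{-0.45},\qquad A=h^{-0.7},\qquad r=h^2A=h^{1.3}.
\end{gather*}
In time $h_1$ the noise spreads a particle over the distances $\ell_x=\nu^{1/2}h_1^{3/2}$ in position and $\ell_v=(\nu h_1)^{1/2}$ in velocity. They satisfy
\begin{equation}\label{scales}
1/\ell_v+h/\ell_x\le2h^{-0.5275},\qquad h\,(r/\ell_x)^3\le h^{0.31}.
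\end{equation}
Finally $M=C_0\sqrt{\log N}$, with $C_0$ so large that $\int_{|v|>M-1}|v|^2f_t\le h^3$ on $[0,T]$.

Let $d(z,z')=|x-x'|/\ell_x+|v-v'|/\ell_v$. Let $\Phi$ be the set of functions with values in $[0,1]$ which are $1$-Lipschitz for $d$. For a signed measure $m$ we put
\[
|m|_+=\sup_{\varphi\in\Phi}\int\varphi\,dm .
\]
We tile the phase space by cubes of side about $h^4$. Their $d$-diameter is less than $h^2$, and at most $h^{-25}$ of them meet $\{|v|\le3M\}$.

For a family of points $(z_i)_{i\in G}$ we write $g_G=\frac1N\sum_{i\in G}\delta_{z_i}$. The family is \emph{dominated} by $f_t$ if there are functions $f^i\ge0$ of mass $1/N$ such that $\sum_{i\in G}f^i\le f_t$ and each $f^i$ is supported in $\{|v|\le M\}\cap\{d(\cdot,z_i)\le2\}$.

\begin{lemma}\label{select}
Every finite family $S$ has a subfamily $G$ dominated by $f_t$ such that $|f_t-g_G|_+\le|f_t-g_S|_++Ch^2$.
\end{lemma}

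\begin{proof}
Put $\lfloor N\int_cf_t\rfloor$ slots at the centre of each cube $c\subset\{|v|\le M\}$. Let $\bar f$ be the measure giving mass $1/N$ to each slot. Then $|f_t-\bar f|_++|\bar f-f_t|_+\le Ch^2$.

Choose $G\subset S$ and an injection of $G$ into the slots so as to minimize the number of empty slots plus the sum of the $d$-distances from the points to their slots. No such distance exceeds $1$, and the minimum is at least $N|\bar f-g_G|_+$. By duality for the assignment problem, the minimum equals $\sum_k\alpha_k-\sum_{i\in S}\alpha'_i$ for some $\alpha_k\le1$ and $\alpha_i'\ge0$ such that $\alpha_k-\alpha'_i$ is at most the distance from slot $k$ to $z_i$. The test function $1\wedge\min_i(\alpha'_i+d(\cdot,z_i))$ shows that this is at most $N|\bar f-g_S|_+$. It remains to take for $f^i$ the restriction of $f_t$ to the cube of the slot of $i$, normalized to mass $1/N$.
\end{proof}

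\subsection{Free motion}

In the rest of this section we fix $t\le T-h$, points $z_j=(x_j,v_j)$ for $1\le j\le N$, and a subfamily $G'$ dominated by $f_t$. We let $D=|f_t-g_{G'}|_+$. The choice $\varphi=1$ shows that $1-\#G'/N\le D$.

Let $\chi$ be a smooth radial function with values in $[0,1]$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. Set
\[
K_R(x)=K(x)\big(1-\chi(x/R)\big),\qquad \bar F=\frac1N\sum_{j=1}^NK_R(\cdot-x_j),\qquad a_i=\bar F(x_i),
\]
and $G=\{i\in G':|a_i|\le A\}$. We have $|K_R|\le C(|x|+R)^{-2}$ and $|\nabla K_R|\le C(|x|+R)^{-3}$. Replacing each $z_i$ by $f^i$ gives, uniformly in $y$,
\begin{equation}\label{sums}
\frac1N\sum_{i\in G'}(|x_i-y|+R)^{-2}\le C,\qquad\frac1N\sum_{i\in G'}(|x_i-y|+R)^{-3}\le C\log N .
\end{equation}
Hence the mean of $|a_i|$ over $G'$ is bounded, and by Jensen's inequality $\sum_{G'}|a_i|^{3/2}\le CN\log N$. Therefore
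\begin{equation}\label{large}
\frac1N\sum_{i\in G'}|a_i|\le C,\qquad \#(G'\setminus G)\le Nh\eta .
\end{equation}
The same replacement, with $\|K-K_R\|_{L^1}\le CR$ and $\|\nabla K_R\|_{L^1}\le C\log N$, gives
\begin{equation}\label{field}
\|\bar F-E_t\|_{L^1}+\frac1N\sum_{i\in G}|a_i-E_t(x_i)|\le C(D+R).
\end{equation}

The \emph{ghost} $\omega_i$ of $i\in G$ is the process which starts at $z_i$ and solves \eqref{eds} with the constant force $a_i$, its own independent Brownian motion, and no collisions. Let $\gamma_i(s)$ be its density at time $s$, and let $g_s=\frac1N\sum_G\gamma_i(s)$. Let $P_s$ be the Markov kernel of the same motion started at an arbitrary point $(x,v)$ with the force $\bar F(x)$.

A Brownian path is \emph{tame} if it stays within $\sqrt h\log N$ of its starting point during $[0,2h]$. This fails with negligible probability. The velocity of a tame ghost stays within $Ch^{0.3}$ of $v_i$, and its position within $Cr$ of $x_i+sv_i$.

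\begin{lemma}\label{free}
We have $P_h\Phi\subset\Phi$. Moreover, for $h_1\le s\le2h$:
\begin{enumerate}
\item[(i)] $g_s\le C$ and $\int g_s\,dv\le C$, and any ball of radius $r$ contains at most $CNr^3$ of the points $x_i+sv_i$, $i\in G$;
\item[(ii)] $\big\|P_s^*f_t-f_t+s\,(v\cdot\nabla_x+\bar F\cdot\nabla_v-\nu\Delta_v)f_t\big\|_{L^1}\le Ch^{1.2}$;
\item[(iii)] $\|g_s-f_t\|_{L^1}\le C(D+h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The law $P_s(z,\cdot)$ is Gaussian. Its covariance is comparable to that of independent coordinates with standard deviations $\nu^{1/2}s^{3/2}$ in $x$ and $(\nu s)^{1/2}$ in $v$. Its centre is
\[
\Gamma_s(x,v)=\big(x+sv+s^2\bar F(x)/2,\ v+s\bar F(x)\big).
\]
Since $s^2\|\nabla\bar F\|_\infty\le Ch^{0.2}$, the centres $\Gamma_s(z)$ and $\Gamma_s(z')$ differ by at most $C(h_1/s)^{1/2}d(z,z')$ standard deviations. So for every measurable $\varphi$ with values in $[0,1]$, the function $P_s\varphi$ is $C(h_1/s)^{1/2}$-Lipschitz for $d$. This proves the first assertion.

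It also shows that $\gamma_i(s)/N$ is at most $C$ times the convolution of the image of $f^i$ under $\Gamma_s$ with a Gaussian of doubled covariance. Both $\Gamma_s$ and, for fixed $v$, its first component are diffeomorphisms with Jacobian at least $1/2$. Summing over $i$ gives the first two bounds in (i). The third follows from domination, because $\ell_x+s\ell_v\le r$.

For (ii), write $\Gamma_s$ as the composition of the three maps
\[
v\mapsto v+s\bar F(x),\qquad x\mapsto x-s^2\bar F(x)/2,\qquad x\mapsto x+sv,
\]
in this order. All errors below are in $L^1$. The first map sends $f_t$ to $f_t-s\bar F\cdot\nabla_vf_t$, with an error $Cs^2\|\bar F\|_{L^2}^2\le Ch^2/R$. The second changes $f_t$ by at most $Cs^2\|\bar F\|_{W^{1,1}}\le Ch^2\log N$. It changes $s\bar F\cdot\nabla_vf_t$ by at most
\[
Cs^3\big(\|\bar F\|_\infty\log N+\|\nabla\bar F\|_\infty\big)\le Ch^{1.2}.
\]
The third map and the noise add $s(-v\cdot\nabla_x+\nu\Delta_v)f_t+O(h^2)$ to $f_t$, and change $s\bar F\cdot\nabla_vf_t$ by $O(h^{3/2}\log N)$.

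Finally $P_s^*(f_t-g_{G'})$ has nonnegative total mass. By the Lipschitz bound above, its positive part has mass at most $CD$. Together with (ii) and \eqref{large}, this gives (iii).
\end{proof}

\subsection{Contacts}

Two paths \emph{touch}, or have a \emph{contact}, when their distance reaches $\eps$. For two Lipschitz paths $\xi,X$ in $\T$, an interval $[s_0,s_1]$ and $b>0$, we have
\begin{equation}\label{shell}
\one\Big\{\min_{[s_0,s_1]}|\xi-X|\le b\Big\}\le\one\{|\xi-X|(s_0)\le2b\}+\frac1b\int_{s_0}^{s_1}\one\{|\xi-X|\le2b\}\,|\dot\xi-\dot X|\,ds .
\end{equation}
Consider random paths with speeds at most $2M$, whose position densities add up to at most $\rho$ at each time. By \eqref{shell}, the expected number of them which come within $b$ of a given path $X$ is at most
\begin{equation}\label{flux}
C\rho\,\Big(b^3+b^2\int_{s_0}^{s_1}(M+|\dot X|)\,ds\Big).
\end{equation}

The relative position of two ghosts is a $C^1$ Gaussian process. By the Kac--Rice formula \cite{AW}, the incoming contacts of $\omega_i$ and $\omega_j$ in $[h_1,2h]$ have intensity
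\begin{equation}\label{rice}
\eps^2\,u_+\,\gamma_i(s,x,v)\,\gamma_j(s,x+\eps n,v_*)\,ds\,dx\,dv\,dv_*\,dn .
\end{equation}
A contact is \emph{regular} if it occurs in $[h_2,h]$ with $u\ge u_0$. For tame ghosts a regular contact is necessarily their first, since $u_0\gg h^{0.3}$. Untame paths contribute negligibly to \eqref{rice}.

Let $\RR_{ij}$ be the event that the first contact of $\omega_i$ and $\omega_j$ is regular. On this event we apply the collision rule at that contact and continue with the same forces and noises, without further collisions. This defines paths $\omega_{ij}$ for $i$ and $\omega_{ji}$ for $j$. Outside $\RR_{ij}$ these paths are just $\omega_i$ and $\omega_j$.

Since $N\eps^2=1$, formulas \eqref{rice}, \eqref{flux} and Lemma \ref{free}(i) give
\begin{equation}\label{count}
\frac1N\sum_{i\ne j}\pp[\RR_{ij}]\le CMh,\qquad\frac1N\sum_{i,j,k\text{ distinct}}\pp[\RR_{ij}\cap\RR_{ik}]\le CM^2h^2 .
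\end{equation}
Likewise, the expected number of contacts in $[h_1,h]$ which are not regular is at most $CN(Mh_2+u_0h)\le Nh\eta$.

\begin{lemma}\label{legs}
For $h_1\le s'\le2h$, the position densities of the $\omega_{ij}(s')$, restricted to the events $\RR_{ij}$, add up to at most $Nh^{0.3}$.
\end{lemma}

\begin{proof}
The centre of mass of the two ghosts is not affected by the collision. It is independent of their relative motion, which determines $\RR_{ij}$. Given the relative motion, the position $\xi$ of $\omega_{ij}(s')$ is therefore Gaussian, with standard deviation between $\ell_x/2$ and $2h^{3/2}$. So its density at $y$ on $\RR_{ij}$ is at most $C\ell_x^{-3}\,\pp[\RR_{ij},\,|\xi-y|\le r]$.

In the variables of \eqref{rice}, tame paths satisfy $\xi=x+(s'-s)w+O(r)$, where $w=v$ if $s'\le s$ and $w=v'$ otherwise. Since $g_s\le C$, integrating \eqref{rice} first in $x$ bounds the sum of these probabilities by $CNM^7hr^3$. We conclude by \eqref{scales}.
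\end{proof}

For a family of functions $\varphi=(\varphi_i)_{i\in G}$, define
\[
Y^0(\varphi)=\frac1N\sum_{i\in G}\varphi_i(\omega_i(h)),\qquad Y^1(\varphi)=\frac1N\sum_{i\ne j}\one_{\RR_{ij}}\big[\varphi_i(\omega_{ij}(h))-\varphi_i(\omega_i(h))\big].
\]
A single function is identified with a constant family. In the next statement $Y^0$ and $Y^1$ may be built from two different families of independent Brownian motions, coupled in any way.

\begin{proposition}\label{ideal}
Let $\theta=h\,(MD+\eta+|\nu-\bar\nu|)$. Then
\begin{equation}\label{ideala}
\ee\sup_{\varphi\in\Phi}\Big[\int\varphi f_{t+h}-Y^0(\varphi)-Y^1(\varphi)\Big]\le D+C\theta .
\end{equation}
If $\|\psi_i\|_{C^3_b}\le1$ for all $i$, then
\begin{equation}\label{idealb}
\ee\,\Big|Y^0(\psi)+Y^1(\psi)-\frac1N\sum_{i\in G}(\psi_i+h\LL_t\psi_i)(z_i)\Big|\le C\theta .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1. Fluctuations.} For uniformly bounded $\varphi_i$, both $Y^0$ and $Y^1$ have variance at most $C/N$. For $Y^1$ this follows from \eqref{count}, because terms with disjoint labels are independent. Apply this to the indicator functions of the cubes, and approximate $\varphi\in\Phi$ by a function constant on each cube. We obtain, for $k=0,1$,
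\[
\ee\sup_\Phi|Y^k-\ee Y^k|\le Ch^2+Ch^{-25}N^{-1/2}\le Ch^2 .
\]
It remains to compute the means.

\smallskip
{\bf Step 2. Collisions.} Let the $\varphi_i$ be bounded by $1$ and $1$-Lipschitz for $d$. Let $\Pi^a_s$ be the kernel of free motion with noise and constant force $a$. By \eqref{rice} and the strong Markov property, $\ee Y^1(\varphi)$ is the integral over $h_2\le s\le h$ and $u\ge u_0$ of
\[
\frac1{N^2}\sum_{i\ne j}u\,\gamma_i(s,x,v)\,\gamma_j(s,x+\eps n,v_*)\big[\Pi^{a_i}_{h-s}\varphi_i(x,v')-\Pi^{a_i}_{h-s}\varphi_i(x,v)\big].
\]
Velocities may be restricted to $|v|,|v_*|\le2M$, and the terms $i=j$ may be added, at a cost $O(h^2)$. We then make three changes. Replacing $g_s(x+\eps n,v_*)$ by $f_t(x,v_*)$ costs $CMh(D+h)$, by Lemma \ref{free}(i) and (iii). Dropping the condition $u\ge u_0$ costs $Cu_0h$. Replacing $a_i$ by $0$ costs $CMh^{1.47}$, by \eqref{scales} and \eqref{large}. Hence
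\begin{equation}\label{meanY1}
\ee Y^1(\varphi)=\int_{h_2}^h\frac1N\sum_{i\in G}\int\gamma_i(s)\,\JJ_t\Pi^0_{h-s}\varphi_i\,dz\,ds+O(\theta).
\end{equation}

\smallskip
{\bf Step 3. Conclusion.} Let $\varphi\in\Phi$. In \eqref{meanY1} we replace $g_s$ by $f_t$, using Lemma \ref{free}(iii) again. By (H2) and \eqref{edp}, $Q(f_t,f_t)$ is of class $C^1$ with Gaussian decay. So $\ee Y^1(\varphi)=h\int\varphi\,Q(f_t,f_t)+O(\theta)$. On the other hand $P_h\varphi\in\Phi$, so that by \eqref{large}
\[
\ee Y^0(\varphi)=\int P_h\varphi\,dg_G\ge\int\varphi\,P_h^*f_t-D-h\eta .
\]
Lemma \ref{free}(ii), \eqref{field} and a Taylor expansion of $f_{t+h}$ now give \eqref{ideala}.

For smooth $\psi_i$, the function $\JJ_t\psi_i$ is Lipschitz with constant $CM$ on $\{|v|\le3M\}$. As $\omega_i$ stays within $Ch^{0.3}$ of $z_i$, \eqref{meanY1} gives $\ee Y^1(\psi)=\frac hN\sum_G\JJ_t\psi_i(z_i)+O(\theta)$. Moreover
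\[
\ee\,\psi_i(\omega_i(h))=\big[\psi_i+h(v\cdot\nabla_x+a_i\cdot\nabla_v+\nu\Delta_v)\psi_i\big](z_i)+O\big(h^{3/2}+h^2A|a_i|\big).
\]
With \eqref{large} and \eqref{field}, this proves \eqref{idealb}.
\end{proof}

\section{Cavity argument}\label{seccav}

We return to the interacting system, with its filtration $(\mathcal F_t)$. Its energy and that of the limit are
\begin{gather*}
\HH_N=\frac1{2N}\sum_i|V^i|^2+\frac1{2N^2}\sum_{i\ne j}W(X^i-X^j),\\
\HH(f)=\frac12\int|v|^2f+\frac12\iint W(x-x')f(z)f(z')\,dz\,dz'.
\end{gather*}
By It\^o's formula $\ee\HH_N$ increases at rate $3\nu$, while $\HH(f_t)$ increases at rate $3\bar\nu$. Using Lemma \ref{init} below, we get
\begin{equation}\label{energy}
\ee\,\HH_N(t)\le\HH(f_t)+C(\eps+|\nu-\bar\nu|),\qquad t\le T .
\end{equation}
In particular $\ee\frac1N\sum_j|V^j_t|^2\le C$, and this remains true up to time $T+1$.

\subsection{Construction of the retained particles}

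Let $t_m=mh$. We construct decreasing sets of labels $G'_m$, measurable with respect to $\mathcal F_{t_m}$, such that $(Z^i_{t_m})_{i\in G'_m}$ is dominated by $f_{t_m}$. We write $D_m=|f_{t_m}-g_{G'_m}|_+$. The set $G_0'$ is given by Lemma \ref{select} applied to all the particles.

Suppose that $G'_m$ is known. We take $t_m$ as the origin of time and use the notation of Section \ref{secind}, with $t=t_m$, $z_j=Z^j_0$ and $G'=G'_m$. Given $\mathcal F_{t_m}$, the ghosts are independent of the true system. We observe the system during $[0,h+h_1]$, which overlaps the next step.

Let $k(x)=C(|x|\vee\eps)^{-2}\chi(x/2R)$, with $C$ such that $|K-K_R|\le k$ for $|x|\ge\eps$. For a set $J$ of labels, the \emph{near force} on a path $\xi$ is
\[
\phi^J(\xi,s)=\frac1N\sum_{j\in J}k(\xi_s-X^j_s).
\]
The path is \emph{halted by $J$} as soon as it touches a particle of $J$ or $\phi^J\ge\Lambda$. For $i\in G\setminus J$, let $q_i^J(s)$ be the probability, given the true system, that $\omega_i$ is halted by $J$ during $[0,s]$. Let also
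\[
\Xi_i^J(s)=\frac CN\sum_{j\in J}\int_0^s\big(|x_i-X^j_{s'}|+R\big)^{-3}\big(M+|V^j_{s'}|\big)\,ds' .
\]
These three quantities increase with $J$. We omit $J$ when it consists of all labels other than $i$, and we write $\phi_i=\phi(X^i,\cdot)$. The constant in $\Xi$ is chosen so that, as long as $|V^i|\le2M$,
\begin{equation}\label{force}
|F^i_s-a_i|\le\phi_i(s)+\Xi_i(s).
\end{equation}

The \emph{alarm} of $i\in G$ rings when $\phi_i\ge\Lambda$, or $\Xi_i\ge\Lambda$, or $q_i\ge1/4$, or $|V^i|>2M$. The particle is \emph{free} until its first contact or its alarm. If two free particles have a regular contact, they form a \emph{pair}. The pair lasts until one of its members has another contact or an alarm. A particle of $G$ is \emph{alive} while it is free or in a pair, and it \emph{dies} when this ends.

Let $S$ be the set of particles alive at time $h$ such that $q(h)<1/8$, both for the particle and for its partner if it has one. We obtain $G'_{m+1}\subset S$ from Lemma \ref{select}.

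When the $B^i$ are tame, \eqref{force} shows that the velocity of a living particle varies by $O(h^{0.3})$, apart from its collision. Hence the speed alarm does not ring, and the members of a pair do not touch each other again. Moreover they started at a distance at least $u_0h_2/2\ge5Mh_1$.

\subsection{Comparison with the ghosts}

Let $I\subset G$ have one or two elements, and let $J$ be its complement in $\{1,\dots,N\}$. We define a law $\qq$ as follows. The particles of $J$ evolve as in \eqref{eds}, with those of $I$ deleted. Independently, $I$ follows $\omega_i$ or $(\omega_{ij},\omega_{ji})$.

Let $\sigma$ be the first time at which some $i\in I$ is halted by $J$, or has $\Xi^J_i\ge\Lambda$ or a speed above $2M$, or at which the two particles of $I$ have a contact other than a first and regular one. Let $\sigma^*$ be the first time at which $q^J_i\ge1/4$ or $\Xi_i^J\ge\Lambda$ for some $i\in I$. It depends only on the paths of $J$. Both times are capped at $h+h_1$. The next lemma holds conditionally on $\mathcal F_{t_m}$.

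\begin{lemma}\label{cavity}
{\rm(i)} If $Y\in[0,N^2]$ is a function of the position paths up to time $\sigma$, then $\ee Y\le3\,\ee_\qq Y$ and $\ee_\qq Y\le3\,\ee Y$, up to negligible terms.

{\rm(ii)} Suppose that $I=\{i\}$, or that $I=\{i,j\}$ with $|x_i-x_j|\ge5Mh_1$. Let $\Psi_s\in[0,N^2]$ be a nondecreasing, right-continuous function of the position paths up to time $s$. Let $\bar\Psi_s$ be its expectation when the paths of $I$ are replaced by their ghosts and those of $J$ are kept fixed. Then, up to a negligible term,
\[
\ee\,\Psi_{\sigma\wedge\sigma^*}\le27\,\ee\,\bar\Psi_{h+h_1}.
\]
\end{lemma}

\begin{proof}
Before $\sigma$ the two dynamics have the same collisions and differ only by their drifts. For $i\in I$ the difference is at most $2\Lambda+C$, as in \eqref{force}, since a single particle exerts a force at most $C/(N\eps^2)=C$. For the other particles, the sum of the squared differences is at most
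\[
C\sum_{i\in I}\sum_{j\in J}\frac{|K(X^j-X^i)|^2}{N^2}\le C\sum_{i\in I}\Big(\phi^J(X^i,\cdot)^2+\frac1{NR^4}\Big)\le C\Lambda^2 .
\]
So the martingale in Girsanov's formula has quadratic variation at most $Ch\Lambda^2/\nu\le Ch^{0.09}$. Under both laws the density then lies in $[1/3,3]$, except with probability $\exp(-h^{-0.09}/C)$. This proves (i).

Under $\qq$, fix the paths of $J$ and a time $s\le\sigma^*$. Each ghost is halted before $s$ with probability at most $1/4$. Two tame ghosts starting $5Mh_1$ apart cannot touch before $h_1$, and by \eqref{flux} they touch later with probability $o(1)$. Hence $\qq[\sigma\ge s\,|\,\text{paths of }J]\ge1/3$. It follows that
\[
\ee_\qq\Psi_{\sigma\wedge\sigma^*}\le\ee_\qq\bar\Psi_{\sigma^*}\le3\,\ee_\qq\int_{[0,\sigma^*]}\one_{\sigma\ge s}\,d\bar\Psi_s=3\,\ee_\qq\bar\Psi_{\sigma\wedge\sigma^*}.
\]
Applying (i) at both ends gives (ii).
\end{proof}

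The right-hand side of (ii) involves the true paths of the other particles, whatever $I$ is. This allows us to sum over $I$ and to use the density bounds of Section \ref{secind}.

We also need to control the speed of the particles which are not free. Let $\beta(s)$ be their proportion among all $N$ particles.

\begin{lemma}\label{speed}
For $0\le s\le h$,
\[
\ee\,\frac1N\sum_{j\text{ not free at }s}\big(M+|V^j_s|\big)\le C\big(M\,\ee\beta(s)+\eta+|\nu-\bar\nu|\big).
\]
\end{lemma}

\begin{proof}
Assume that the $B^i$ are tame. A free particle stays within $CMh$ in position, and $Ch^{0.3}$ in velocity, of the support of its function $f^i$. The sum of these functions is at most $f_t$ and has mass $1-\beta(s)$. Thus
\[
\frac1N\sum_{i\text{ free}}|V^i_s|^2\ge\int|v|^2f_t-M^2\beta(s)-\eta .
\]
In the potential energy we keep only the free particles, and we replace $W\ge0$ by $W'=W\,(1-\chi(\cdot/h^{1/4}))$. This function is $Ch^{-1/2}$-Lipschitz, and $\|W-W'\|_{L^1}\le Ch^{1/2}$. So the potential energy is at least that of $f_t$, minus $C\beta(s)+\eta$. Comparing with \eqref{energy}, we find
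\[
\ee\,\frac1N\sum_{j\text{ not free}}|V^j_s|^2\le C\big(M^2\,\ee\beta(s)+\eta+|\nu-\bar\nu|\big).
\]
We conclude by $|v|\le M+|v|^2/M$.
\end{proof}

\subsection{The number of lost particles}

Let $e_0=1$ and $e_m=h$ for $m\ge1$, and put
\[
\theta_m=Mh\,\ee D_m+e_m\eta+h\,|\nu-\bar\nu| .
\]

\begin{proposition}\label{loss}
The expected number of pairs is at most $CNMh$. Moreover
\[
\frac1N\,\ee\,\#(G\setminus S)\le C\theta_m,\qquad\mathcal E:=\frac1N\,\ee\sum_{i\in G}\int_0^h\one_{\{i\text{ alive}\}}\,|F^i_s-a_i|\,ds\le e_mh^{0.54}.
\]
\end{proposition}

\begin{proof}
In this proof \emph{mean number} stands for expected number divided by $N$. Let $\Theta$ be the integral over $[0,h]$ of the left-hand side in Lemma \ref{speed}.

\smallskip
{\bf Step 1. Bounds after time $h_1$.} By \eqref{sums}, $\frac1N\sum_G\ee\,\Xi_i(h+h_1)\le CMh\log N$. So the mean number of alarms caused by $\Xi$ is at most $h\eta$.

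The true paths are independent of the ghosts, whose total density is at most $CN$. We may therefore apply \eqref{flux} to each true path, and we obtain three bounds.
\begin{enumerate}
\item[(a)] Summing over dyadic radii $b$ between $\eps$ and $8R$,
\[
\frac1N\sum_{i\in G}\ee\sup_{[h_1,h+h_1]}\phi(\omega_i,\cdot)\le C(R+Mh\log N)\le CR .
\]
Hence the mean number of ghosts whose near force reaches $\Lambda$ in this interval is at most $CR/\Lambda\le h\eta$.
\item[(b)] The mean number of ghosts which touch a particle during $[h,h+h_1]$ is at most $CMh_1\le h\eta$.
\item[(c)] The mean number of ghosts which touch, during $[h_1,h]$, a particle that is not free is at most $C(\Theta+\eps)$.
\end{enumerate}
By Lemma \ref{cavity}(ii), these bounds hold for the true particles up to the time they stop being free. In (c) we then count only contacts with a particle which is outside $G$ or has had an earlier contact. This condition depends only on the paths of the other particles, as the lemma requires.

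Next we apply Lemma \ref{cavity}(ii) to $I=\{i,j\}$. Here $\Psi_s$ is the indicator that, by time $s$, the two particles have had a regular collision and one of them has then touched a particle of $J$ or felt $\phi^J\ge\Lambda/2$. With Lemma \ref{legs} and \eqref{flux} we find:
\begin{enumerate}
\item[(d)] The mean number of pairs ended by a contact or by the near force is at most $Ch^{0.3}(Mh+R/\Lambda)\le h\eta$.
\end{enumerate}
Finally Lemma \ref{cavity}(i) and \eqref{rice} bound the contacts between two free particles:
\begin{enumerate}
\item[(e)] During $[h_1,h]$, the mean number of regular contacts is at most $CMh$, and that of the other contacts is at most $Ch\eta$.
\end{enumerate}
This proves the first assertion.

\smallskip
{\bf Step 2. The beginning of a step.} Suppose that a particle of $S$ dies during $(h,h+h_1]$. Then the particle or its partner has a contact, or an alarm caused by $\phi$ or $\Xi$, or an increase of $q$ by at least $1/8$. By Step 1 the first causes have mean number $O(h\eta)$. So has the last, by Markov's inequality and the ghost bounds (a) and (b). Hence
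\begin{equation}\label{layer}
\frac1N\,\ee\,\#\{i\in S:\ i\text{ dies in }(h,h+h_1]\}\le Ch\eta .
\end{equation}
Let $L_m$ be the mean number of particles of $G$ whose true path is halted during $[0,h_1]$. Being halted does not depend on the step under consideration. So \eqref{layer} for the previous step, or Lemma \ref{init} if $m=0$, gives
\[
L_m\le Ce_m\eta .
\]
Note that \eqref{layer} does not involve $L_m$, so that no constant accumulates from one step to the next.

\smallskip
{\bf Step 3. Large values of $q$.} We bound the mean number of particles $i$ such that $q_i$ reaches $1/8$ in $[0,h]$ and $i$ is alive until then.

Suppose first that $q_i$ reaches $1/16$ at a time $s^*\le h_1$. Use $\qq$ with $I=\{i\}$, and let $\mathcal A$ be the event that $s^*\le h_1$ and $\Xi_i<\Lambda$ on $[0,s^*)$. This event depends only on the other particles. Given their paths, on $\mathcal A$, particle $i$ is halted by time $s^*$ with probability at least $1/16$. Applying Lemma \ref{cavity}(i) twice,
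\[
\pp[\,s^*\le h_1,\ i\text{ free on }[0,s^*)\,]\le3\,\qq[\mathcal A]\le C\,\pp[\,i\text{ is halted in }[0,h_1]\,].
\]
These particles thus have mean number at most $CL_m$.

Otherwise $\omega_i$ is halted during $[h_1,h]$ with probability at least $1/16$. When the paths are tame, a free particle $j$ can be within $2\eps$ of $\omega_i$ at time $s$ only if $x_j+sv_j$ is within $Cr$ of $x_i+sv_i$. By Lemma \ref{free}(i) there are at most $CNr^3$ such particles. The position density of $\omega_i$ is at most $C\ell_x^{-3}$. So by \eqref{shell} and \eqref{scales}, $\omega_i$ touches a free particle with probability at most $CMh^{0.31}$. It is therefore halted by the near force, or by a particle which is not free, with probability at least $1/20$. By Markov's inequality and the ghost bounds (a) and (c), this case has mean number at most $C(\Theta+h\eta)$.

\smallskip
{\bf Step 4. Losses.} The preceding steps cover all the ways of leaving $S$ except two. A particle may be lost with its partner, which at most doubles the count. Or a free particle may touch a particle of $G$ which has had an alarm but no contact. The latter causes at most one such loss, so this also at most doubles the count. Hence the mean number $\lambda$ of $G\setminus S$ satisfies
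\[
\lambda\le C(\Theta+e_m\eta).
\]
On the other hand, by \eqref{large} and (e),
\begin{equation}\label{beta}
\ee\beta(s)\le\ee D_m+\lambda+CMh,\qquad0\le s\le h .
\end{equation}
Lemma \ref{speed} then gives $\Theta\le C(\theta_m+Mh\lambda)$. Since $Mh\to0$, we obtain $\lambda\le C\theta_m$.

\smallskip
{\bf Step 5. The force.} For $m=0$, \eqref{force} gives $\mathcal E\le2\Lambda h\le h^{0.54}$. Let $m\ge1$. The term $\Xi_i$ in \eqref{force} contributes at most $CMh^2\log N$. By (a), the near force on free particles during $[h_1,h]$ contributes at most $ChR$. The same holds during $[0,h_1]$ for the particles which are still free in the sense of the previous step.

Every other particle which contributes belongs to a pair in this step or the previous one, or is counted in \eqref{layer} for the previous step. These particles have mean number at most $CMh$, and each contributes at most $\Lambda h$. Altogether
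\[
\mathcal E\le C(Mh^2\log N+hR+M\Lambda h^2)\le h^{1.54}.\qedhere
\]
\end{proof}

\section{Coupling argument}\label{seccou}

We keep the notation of the previous section. We now show that the particles of $S$ behave like the independent particles of Section \ref{secind}.

\begin{proposition}\label{coupling}
On an extension of the probability space one can build $Y^0$ and $Y^1$, each from Brownian motions which are independent given $\mathcal F_{t_m}$, so that
\[
\ee\sup_\varphi\Big|\frac1N\sum_{i\in S}\varphi_i(Z^i_h)-Y^0(\varphi)-Y^1(\varphi)\Big|\le C\theta_m .
\]
The supremum runs over all families of functions $\varphi_i$ which are bounded by $1$ and $1$-Lipschitz for $d$.
\end{proposition}

\begin{proof}
{\bf Step 1. Free motion.} We build $Y^0$ from the true Brownian motions $B^i$. For $i\in G$ set
\[
\tilde B^i_s=B^i_s+\frac1{\sqrt{2\nu}}\int_0^s\one_{\{i\text{ alive}\}}\,(F^i_{s'}-a_i)\,ds' ,
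\]
and let $\tilde\omega_i,\tilde\omega_{ij}$ be the ghosts driven by these paths. A particle coincides with $\tilde\omega_i$ while it is free, and with $\tilde\omega_{ij}$ while it is paired with $j$. Let $\mathcal P$ be the set of pairs contained in $S$. Then
\begin{equation}\label{split}
\sum_{i\in S}\varphi_i(Z^i_h)=\sum_{i\in S}\varphi_i(\tilde\omega_i(h))+\sum_{(i,j):\,\{i,j\}\in\mathcal P}\big[\varphi_i(\tilde\omega_{ij}(h))-\varphi_i(\tilde\omega_i(h))\big].
\end{equation}
After division by $N$, the first sum differs from $Y^0(\varphi)$ by a quantity whose supremum has expectation at most
\[
\frac1N\,\ee\,\#(G\setminus S)+\Big(\frac1{\ell_v}+\frac h{\ell_x}\Big)\mathcal E\le C\theta_m ,
\]
by Proposition \ref{loss} and \eqref{scales}.

\smallskip
{\bf Step 2. Transportation.} Let $H$ be the entropy of the law of $(\tilde B^i)_{i\in G}$ on $[0,h]$, given $\mathcal F_{t_m}$, with respect to the product Wiener measure. By Girsanov's theorem and \eqref{force},
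\[
\ee H\le\frac{2\Lambda}{4\nu}\,N\mathcal E\le Ne_mh^{0.08}.
\]
Inequality \eqref{marton} couples these paths with independent Brownian motions $\hat B^i$. We take $\hat B$ conditionally independent of the true system given $\tilde B$ and $\mathcal F_{t_m}$, and we build $Y^1$ from it. Let $\hat{\mathcal P}$ be the set of $\{i,j\}$ for which $\RR_{ij}$ holds for $\hat B$. Say that $i$ is \emph{changed} if $\hat B^i\ne\tilde B^i$.

Consider the set of particles belonging to a true pair, and the set of particles belonging to an element of $\hat{\mathcal P}$. The first is determined by the true system and the second by $\hat B$. Each has expected size at most $CNMh$, by Proposition \ref{loss} and \eqref{count}. By \eqref{marton} and the Cauchy--Schwarz inequality, the expected number of changed particles in these two sets is at most
\begin{equation}\label{changed}
C\,(NMh\;\ee H)^{1/2}\le Ne_m\eta .
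\end{equation}

\smallskip
{\bf Step 3. Comparison of the collisions.} An element of $\mathcal P$ with no changed member belongs to $\hat{\mathcal P}$. It gives the same contribution to \eqref{split} and to $NY^1(\varphi)$.

Conversely, the elements of $\hat{\mathcal P}$ which meet another element have expected number at most $CNM^2h^2$, by \eqref{count}. Let $\{i,j\}$ be one of the others, with both members unchanged and in $S$. If $i$ and $j$ are free until the contact of their ghosts, then $\{i,j\}\in\mathcal P$. If not, one of them, say $i$, has earlier formed a pair with some $k\ne j$. This $k$ is changed, since otherwise $\{i,k\}$ would belong to $\hat{\mathcal P}$. Each $k$ arises at most once in this way.

The expected number of terms on which the second sum in \eqref{split} and $NY^1(\varphi)$ disagree is therefore at most $CN\theta_m$, by \eqref{changed} and Proposition \ref{loss}. Each term is bounded by $2$.
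\end{proof}

\section{Conclusion of the argument}\label{secfin}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{select},
\[
D_{m+1}\le\sup_{\varphi\in\Phi}\Big[\int\varphi f_{t_{m+1}}-\frac1N\sum_{i\in S}\varphi(Z^i_{t_{m+1}})\Big]+Ch^2 .
\]
Proposition \ref{coupling} and \eqref{ideala} then give
\[
\ee D_{m+1}\le\ee D_m+C\theta_m=(1+CMh)\,\ee D_m+Ce_m\eta+Ch|\nu-\bar\nu| .
\]
We have $\ee D_0\le Ch^2$ by Lemmas \ref{init} and \ref{select}, and $\sum_me_m\le1+T$. Hence
\begin{equation}\label{gronwall}
\max_m\ee D_m+\sum_m\theta_m\le e^{CM}\big(\eta+|\nu-\bar\nu|\big).
\end{equation}

At any time in step $m$, transport each free particle to its function $f^i$, and the remaining mass arbitrarily. By Lemma \ref{speed} and \eqref{beta}, the expected cost is at most
\[
C\big(M\,\ee D_m+M\theta_m+\eta+|\nu-\bar\nu|\big).
\]
Moreover $W_1(f_{t_m},f_t)\le Ch$ during the step. Since $M=C_0\sqrt{\log N}$ and $\eta\le N^{-1/25000}$, the theorem follows from \eqref{gronwall}.
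\end{proof}

\begin{proof}[Proof of Theorem \ref{path}]
The right-hand side of \eqref{gronwall} now tends to $0$.

\smallskip
{\bf Step 1. Two times.} For $\varrho\ge1$, let $\LL^\varrho_t$ be the generator $\LL_t$ with $\JJ_t$ multiplied by $\chi(v/\varrho)$. Let $P^\varrho_{s,t}$ be its Markov propagator. In the variable $w=v_*-v$ we have $v'=v+(w\cdot n)n$, so the truncated jump operator is bounded on $C^3_b$. Hence, for $\psi\in C_b^3$ with $|\psi|\le1$, the functions $\psi_s=P^\varrho_{s,t}\psi$ are bounded in $C^3_b$. They satisfy $|\psi_s|\le1$ and $\partial_s\psi_s=-\LL^\varrho_s\psi_s$. Thus, for fixed $\varrho$,
\[
\big|\psi_{t_{m+1}}+h\LL_{t_m}\psi_{t_{m+1}}-\psi_{t_m}\big|\le h\,(1+|v|^2)\,\big(C/\varrho+o(1)\big).
\]

Let $s<t$ be multiples of $h$, and let $w_i\in[-1,1]$ be $\mathcal F_s$-measurable weights. In each step between $s$ and $t$ we apply Proposition \ref{coupling} and \eqref{idealb} to the family $w_i\psi_{t_{m+1}}$, and we sum over $m$. The errors add up to $o(1)$ by \eqref{gronwall}. A particle leaves the sets $G'_m$ only once, and the proportion which does so is at most $D_{T/h}$. With the energy bound, we obtain
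\begin{equation}\label{twotimes}
\ee\,\Big|\frac1N\sum_{i=1}^Nw_i\,\big[\psi(Z^i_t)-P^\varrho_{s,t}\psi(Z^i_s)\big]\Big|\le\frac C\varrho+o(1).
\end{equation}
By It\^o's formula, the limit process satisfies the corresponding relation in expectation, with error $C/\varrho$.

\smallskip
{\bf Step 2. Paths.} Fix $k$ equally spaced times in $[0,T]$, rounded to multiples of $h$, and smooth functions $\psi^1,\dots,\psi^k$ on $\T$ bounded by $1$. We apply \eqref{twotimes} from the last time down to time $0$, with the product of the earlier factors as weight. At time $0$ we use Theorem \ref{main}. Letting $N\to\infty$ and then $\varrho\to\infty$, we see that the empirical mean of the product of the $\psi^l$ along the paths converges in $L^1$ to its mean under $\mu_{[0,T]}$. As $(\T)^k$ is compact, the empirical measure of the positions at these times converges in expected $W_1$ distance.

By the energy bound, the H\"older seminorms of order $1/2$ of the paths have bounded mean, both for the particles and for the limit process. Replacing a path by its values at the $k$ times therefore costs at most $Ck^{-1/2}$ in the uniform metric. Letting $k\to\infty$ concludes the proof.
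\end{proof}

\section*{Appendix. Existence of the dynamics and initial law}

We first check that, for any number of spheres and almost every initial configuration, the collisions are almost surely binary, transversal and locally finite in number. The argument is Alexander's \cite{Ale}. We may take a bounded initial density with compact support.

Until the first failure of these properties, the solution is built one collision at a time and is pathwise unique. For fixed Brownian paths it preserves Lebesgue measure, because the motion between collisions does and the collision rule preserves the flux through the boundary. So the density of the configurations which have not failed stays bounded. By It\^o's formula for the energy, the speeds stay finite.

Restrict to the event that the speeds and the H\"older norms of order $1/3$ of the noises are at most $\varrho$ on $[0,T+1]$. In this paragraph constants depend on $N$ and $\varrho$. A first failure in $[t,t+\delta]$ requires one of two situations at time $t$. Either two distinct couples of spheres are within $O(\delta)$ of contact, or one couple is, with a normal relative velocity $O(\delta^{1/3})$. These configurations have volume $O(\delta^{4/3})$. Summing over $O(1/\delta)$ intervals, then letting $\delta\to0$ and $\varrho\to\infty$, proves the claim.

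In particular the law of the system is absolutely continuous at each time. The subsystems used in Section \ref{seccav} are thus almost surely well defined.

\begin{lemma}\label{init}
We have $\ee\,\HH_N(0)\le\HH(f_0)+C\eps$ and $\ee\,|f_0-\hat\mu^N_0|_+\le Ch^2$. The probability that a given particle is halted during $[0,h_1]$ is at most $\eta$.
\end{lemma}

\begin{proof}
The other spheres exclude a volume at most $CN\eps^3=C\eps$. So the conditional density of one particle given the others is at most $(1+C\eps)f_0$, and the two-particle marginal is at most $(1+C\eps)f_0\otimes f_0$. Since $W\ge0$, this gives the first bound. It also gives $\sum_c\ee\,(\hat\mu_0^N(c)-\int_cf_0)^2\le C\eps$, the sum being over the cubes. The second bound follows by the Cauchy--Schwarz inequality.

For the last one, stop particle $i$ at its first contact, or when
\[
\frac CN\sum_{j\ne i}\big(|X^i-X^j|\vee\eps\big)^{-2}\ge\Lambda .
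\]
The constant is chosen so that the left-hand side dominates both $\phi_i$ and $|F^i|$. The proof of Lemma \ref{cavity}(i) compares the stopped system with the one in which $i$ neither feels nor exerts a force. Up to a factor $2$, we may also take $Z^i_0$ independent of the other particles, with density $f_0$.

The position density of $i$ is then bounded at all times, and its speed exceeds $2M$ with probability $O(h^3)$. The other particles have bounded mean energy. Applying \eqref{flux} with $b=\eps$ and with all dyadic $b\in[\eps,1]$, we find that $i$ is stopped before $h_1$ with probability at most $C(Mh_1+1/\Lambda)\le\eta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale} R.~K. Alexander. \emph{The infinite hard-sphere system}. PhD thesis, University of California, Berkeley, 1975.

\bibitem{Ayi} N.~Ayi. From Newton's law to the linear Boltzmann equation without cut-off. \emph{Comm. Math. Phys.} 350 (2017).

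\bibitem{AW} J.-M. Aza\"is and M.~Wschebor. \emph{Level sets and extrema of random processes and fields}. Wiley, 2009.

\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella. Cluster expansion for a dilute hard sphere gas dynamics. \emph{J. Math. Phys.} 63 (2022).

\bibitem{Bol} F.~Bolley. Quantitative concentration inequalities on sample path space for mean field interaction. arXiv preprint, 2005; \emph{ESAIM Probab. Stat.} 14 (2010).

\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration inequalities}. Oxford University Press, 2013.

\bibitem{BJS} D.~Bresch, P.-E. Jabin and J.~Soler. A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. arXiv:2203.15747.

\bibitem{CRT} N.~Cazacu, A.~Richard and M.~Toma\v sevi\'c. Uniform-in-time propagation of chaos for singular $L^k$ interaction kernels with rates. arXiv:2610.15852.

\bibitem{DHM} Y.~Deng, Z.~Hani and X.~Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.

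\bibitem{DJ} M.~Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{FP} M.~Feistl-Held and P.~Pickl. On the mean-field limit for the Vlasov--Poisson system. Preprint, 2025.

\bibitem{FW} X.~Feng and Z.~Wang. Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.

\bibitem{GST} I.~Gallagher, L.~Saint-Raymond and B.~Texier. \emph{From Newton to Boltzmann: hard spheres and short-range potentials}. European Mathematical Society, 2013.

\bibitem{Guo} Y.~Guo. The Vlasov--Poisson--Boltzmann system near Maxwellians. \emph{Comm. Pure Appl. Math.} 55 (2002).

\bibitem{JTT} J.-F. Jabir, D.~Talay and M.~Toma\v sevi\'c. Mean-field limit of a particle approximation of the one-dimensional parabolic-parabolic Keller--Segel model without smoothing. \emph{Electron. Commun. Probab.} 23 (2018).

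\bibitem{JW} N.~Jiang and J.~Wu. Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems. arXiv:2609.23709.

\bibitem{Lan} O.~E. Lanford. Time evolution of large classical systems. In \emph{Lecture Notes in Physics} 38, Springer, 1975.

\bibitem{Mar} K.~Marton. A measure concentration inequality for contracting Markov chains. \emph{Geom. Funct. Anal.} 6 (1996).

\bibitem{NN} P.~T. Nam and T.~T. Nguyen. Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.

\bibitem{OVY} S.~Olla, S.~R.~S. Varadhan and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155 (1993).

\bibitem{OAI} OpenAI. The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals. Preprint, github.com/openai/math, 2026.

\bibitem{Rez} F.~Rezakhanlou. Boltzmann--Grad limits for stochastic hard sphere models. \emph{Comm. Math. Phys.} 248 (2004).

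\bibitem{Szn} A.-S. Sznitman. Topics in propagation of chaos. In \emph{Lecture Notes in Mathematics} 1464, Springer, 1991.

\end{thebibliography}

\end{document}
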